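\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\orb}{\operatorname{orb}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\voa}{vertex operator algebra}
\newcommand{\strathol}{strongly rational, holomorphic}

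\begin{document}

\title{Schellekens' List and the Order of the Automorphism Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Van Ekeren, Lam, M\"oller and Shimakura proved that a \strathol{} \voa{} $V$ of central charge $24$ with $V_1\neq\{0\}$ is a cyclic orbifold of the Leech lattice \voa{}. Such a $V$ has infinitely many automorphisms. We obtain the same conclusion assuming only that $V$ has more than $7920$ automorphisms.

In particular, if $V_1=\{0\}$ and $V$ has more than $7920$ automorphisms, or a single automorphism of prime order at least $13$, then $V$ is the moonshine module. Unitarity is not assumed. The full uniqueness conjecture for the moonshine module is not proved here.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Only $71$ Lie algebras can occur as the weight-one space of a \strathol{} \voa{} $V$ of central charge $24$ \cite{Sch93,EMS20}. Each of the $70$ non-zero ones belongs to exactly one such $V$, a fact that now has several uniform proofs \cite{BLS22,HM22,MS23,MS24}. These \voa{}s have a common origin in the Leech lattice $\Lambda$:
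\begin{thm*}[\cite{ELMS21}]
If $V_1\neq\{0\}$, then $V\cong V_\Lambda^{\orb(g)}$ for a generalised deep hole $g\in\Aut(V_\Lambda)$.
\end{thm*}
M\"oller and Scheithauer refined this to a bijection with certain classes of generalised deep holes \cite{MS23}. All of these results need a non-zero vector of weight one. Removing that hypothesis is equivalent to the conjecture of Frenkel, Lepowsky and Meurman \cite{FLM88} that the moonshine module $V^\natural$ is the only such \voa{} with $V_1=\{0\}$ (see Remark~\ref{rem:open}, and \cite{CC26} for a recent discussion).

The known cases of the conjecture presuppose a piece of the structure of $V^\natural$. Dong, Griess and Lam assume, among other things, that $V_2$ is the Griess algebra \cite{DGL07}. Lam and Yamauchi assume a Virasoro frame \cite{LY07}, and Abe, Lam and Yamada reduce this to two orthogonal Ising vectors \cite{ALY17}. The characterisation in \cite{CLS18} requires that $\Aut(V)$ is the Monster, together with further conditions.

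\medskip

If $V_1\neq\{0\}$, then $\Aut(V)$ is infinite. We show that a modest lower bound on its order is all that is needed.
\begin{thm*}[Theorem~\ref{thm:main}]
Let $V$ be a \strathol{} \voa{} of central charge $24$ with more than $7920$ automorphisms. Then $V\cong V_\Lambda^{\orb(g)}$ for a generalised deep hole $g\in\Aut(V_\Lambda)$. Up to isomorphism there are exactly $71$ such \voa{}s, one for each Lie algebra on Schellekens' list.
\end{thm*}
For comparison, the Monster has order about $8\cdot10^{53}$. The new content is the case $V_1=\{0\}$, where we prove more:
\begin{thm*}[Theorem~\ref{thm:bound}]
Let $V$ be a \strathol{} \voa{} of central charge $24$ with $V_1=\{0\}$ and $V\not\cong V^\natural$. Then $\Aut(V)$ is the Mathieu group $M_{11}$, of order $7920$, or its order divides one of $2160$, $3024$, $3960$ and $7560$.
\end{thm*}
So $V_1=\{0\}$ implies $V\cong V^\natural$ as soon as $\Aut(V)$ contains an element of prime order $p\geq13$, or a subgroup $\Z_5^2$ or $\Z_7^2$. Along the way we show that an element of order $9$, $10$ or $16$, or a subgroup $\Z_2^3$, $\Z_4\times\Z_2$ or $\Z_3^3$, also suffices.

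\medskip

The usual way to recognise $V^\natural$ is to find an automorphism whose twisted module contains a vector of weight one, so that the orbifold construction leads to $V_\Lambda$. This idea goes back to Tuite \cite{Tui95} and was completed by Carnahan \cite{Car18}. It says nothing about the other automorphisms. For example, orbifolding $V^\natural$ by an element of order $71$ just returns $V^\natural$.

We make use of these other automorphisms. Pairing the twisted characters with Eisenstein series of weight $2$, in the spirit of the dimension formula of \cite{MS23}, we show that in a counterexample to the conjecture every non-trivial twisted module contains exactly one state of weight less than $1$. For the Fricke classes of the Monster this property is known \cite{Tui95,Car12}. Each such state extends to a copy of $\mathfrak{sl}_2$, whose Weyl reflection acts on the fixed-point subalgebra. This construction is due to Paquette, Persson and Volpato \cite{PPV17} and was developed by Volpato \cite{Vol26} to obtain self-dualities and parafermion subalgebras. Our main observation is that these states behave like a root system and that products of their reflections create further automorphisms of $V$. Only small finite groups are compatible with this.

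\subsection*{Outline}
Section~\ref{sec:orb} collects results on orbifolds and shows that $\Aut(V)$ is finite if $V_1=\{0\}$. Section~\ref{sec:roots} constructs the reflections. In Section~\ref{sec:twisted} we determine the lowest weights of the twisted modules of a counterexample. Sections \ref{sec:abelian} and \ref{sec:normal} study its abelian groups of automorphisms and their normalisers. The main theorems are proved in Section~\ref{sec:proof}.


\section{Holomorphic Vertex Operator Algebras and Orbifolds}\label{sec:orb}
In this section we fix notation and state the results on \voa{}s that we rely on.

We write $\e(t)=\exp(2\pi i t)$ and $q=\e(\tau)$, and $\rho(W)$ is the conformal weight of a module $W$. \emph{Strongly rational} means rational, $C_2$-cofinite, self-contragredient and of CFT-type. The \emph{positivity condition} asks that $\rho(W)>0$ for all irreducible modules other than the \voa{} itself.

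If $U$ is strongly rational, then $U_1$ is reductive \cite{DM04b}, and each simple subalgebra of $U_1$ has positive integral level and generates the simple affine \voa{} of that level \cite{DM06}. From now on $V$ is strongly rational and holomorphic of central charge $24$. Then $V_1$ is zero or semisimple, or $V\cong V_\Lambda$ \cite{DM04a,DM04b}. If $V_1=\{0\}$, the character of $V$ is $J=q^{-1}+196884q+\ldots$.

\subsection{Group-Like Fusion}
Let $U$ be strongly rational and satisfy the positivity condition, and suppose that all irreducible $U$-modules are simple currents. We then say that $U$ has \emph{group-like fusion}. The following is shown in Sections 3 and 4 of \cite{EMS20}.

The irreducible modules $W^\gamma$ are indexed by a finite abelian group $D$, and $W^{-\gamma}$ is the contragredient of $W^\gamma$. The map $Q(\gamma)=\rho(W^\gamma)+\Z$ is a non-degenerate quadratic form with bilinear form $B(\beta,\gamma)=Q(\beta+\gamma)-Q(\beta)-Q(\gamma)$. For an isotropic subgroup $H$ the sum $\bigoplus_{\gamma\in H}W^\gamma$ is a strongly rational \voa{}, unique as an extension of $U$ \cite{DM04b}. Its irreducible modules are the sums over the cosets in $H^\perp/H$. In central charge $24$ the characters satisfy
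\begin{equation}\label{eq:weil}
\ch_\gamma(\tau+1)=\e(Q(\gamma))\ch_\gamma(\tau),\qquad
\ch_\gamma(-1/\tau)=\frac{1}{\sqrt{|D|}}\sum_{\beta\in D}\e(-B(\beta,\gamma))\ch_\beta(\tau).
\end{equation}
The group $\Aut(U)$ acts on $D$ by isometries, preserving the characters.

\subsection{Abelian Orbifolds}\label{sec:abelianorb}
Let $g\in\Aut(V)$ have finite order $n$. There is a unique irreducible $g$-twisted module $V(g)$ \cite{DLM00}, with weights in $\rho(V(g))+(1/n)\Z$. The \voa{} $V^g$ is strongly rational \cite{Miy15,CM16}. By Section~5 of \cite{EMS20} it has $n^2$ irreducible modules, all simple currents, each occurring in exactly one $V(g^i)$. Moreover $\rho(V(g))\in(1/n^2)\Z$, and $T_g=\tr_Vg\,q^{L_0-1}$ satisfies
\begin{equation}\label{eq:S}
T_g(-1/\tau)=\pm\ch_{V(g)}(\tau).
\end{equation}
None of this requires positivity.

Let $h(g)$ be the order of $n\rho(V(g))$ in $\Q/\Z$, a divisor of $n$. Thus $g$ has type~$0$ exactly if $h(g)=1$. In that case, assuming positivity, $D=\Z_n\times\Z_n$ with $Q(i,j)=ij/n$, and
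\[
V(g^i)=\bigoplus_jW^{(i,j)},\qquad V^{\orb(g)}=\bigoplus_iW^{(i,0)}.
\]
The grading by $i$ defines an automorphism $\zeta$ of $V^{\orb(g)}$ with twisted module $\bigoplus_iW^{(i,1)}$, and the orbifold construction for $\zeta$ returns $V$.

Now let $A\leq\Aut(V)$ be any finite abelian group with $\rho(V(g))>0$ for all $g\in A\setminus\{1\}$. Then $V^A$ is strongly rational \cite{CM16}, and each irreducible $V^A$-module occurs in exactly one $V(g)$. Those in $V(g)$ correspond to the irreducible projective representations of $A$ with the cocycle given by the action on $V(g)$, and their quantum dimensions are the degrees of these representations \cite{DRX17}. Hence, if all these cocycles are trivial, $V^A$ has group-like fusion \cite{DJX13} and $|D|=|A|^2$.

In this situation the summands of $V$ form a subgroup $\hat A=\hat A^\perp$ of $D$, the character group of $A$. We say that $\gamma$ lies in the \emph{sector} $g$ if $W^\gamma$ occurs in $V(g)$. The sector is determined by $B(\gamma,\cdot)|_{\hat A}$, and this identifies $D/\hat A$ with $A$. An automorphism of $V^A$ that stabilises $\hat A$ lifts to an automorphism of $V$, unique up to $A$ \cite{Shi04}. The lift normalises $A$ and acts on $A$ as the original automorphism acts on $D/\hat A$.

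\subsection{Finiteness}
The next statement is a special case of a recent theorem of Han \cite{Han26}. We give a short independent proof.
\begin{prop}\label{prop:finite}
If $V_1=\{0\}$, then $\Aut(V)$ is finite.
\end{prop}
\begin{proof}
By Theorem~3.1 in \cite{Hoe08} the space $V_2$ is a conformal $11$-design. This has two consequences. First, the quadratic Casimir vector of weight $6$ lies in the Virasoro subalgebra, so that $V$ is generated by $V_2$ (\cite{TV14}, Proposition~4.4 and Remark~4.5). Hence $\Aut(V)$ is an algebraic group acting faithfully on $V_2$ \cite{DG02}. Second, the Matsuo--Norton trace formulae hold \cite{Mat01,Yam14}. Write $ab=R_ab=a_1b$ and $(a|b)\mathbf{1}=a_3b$ on $V_2$. If $a,b,u,v$ are orthogonal to the Virasoro vector $\omega$, then $\tr R_aR_b=4620(a|b)$ and
\begin{align*}
\tr R_aR_uR_vR_b={}&166(au|vb)-116(av|ub)+166(ab|uv)\\
&+52\bigl((a|u)(v|b)+(a|v)(u|b)+(a|b)(u|v)\bigr).
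\end{align*}

Let $\delta$ be in the Lie algebra of $\Aut(V)$. It is skew-symmetric, kills $\omega$ and satisfies $[\delta,R_a]=R_{\delta a}$. So $\tr\delta R_aR_b=\frac12\tr R_{\delta a}R_b=2310(\delta a|b)$. For an orthonormal basis $\{a_i\}$ of $\omega^\perp$ this says that $\sum_iR_{\delta a_i}R_{a_i}=2310\,\delta$. Put $u=\delta a_i$ and $v=a_i$ in the quartic formula and sum over $i$. The terms symmetric in $u,v$ drop out, leaving
\[
2310^2(\delta b|a)=(166+116)\cdot2310\,(\delta b|a).
\]
Hence $\delta=0$.
\end{proof}


\section{Roots and Reflections}\label{sec:roots}
In this section $U$ is a \voa{} with group-like fusion and $U_1=\{0\}$. We attach a reflection to every module of conformal weight less than $1$.

\begin{defi}
An element $x\in D$ is a \emph{root} if $0<\rho(W^x)<1$. Its \emph{level} is the number $k$ with $\rho(W^x)=1-1/k$.
\end{defi}
An \emph{Ising vector} is a Virasoro vector generating the simple Virasoro \voa{} of central charge $1/2$. The construction in the following proof is that of \cite{PPV17,Vol26}. We need it for arbitrary $D$.

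\begin{prop}\label{prop:root}
Let $x$ be a root of level $k$.
\begin{enumerate}
\item The level $k$ is an integer, and $kx=0$.
\item There is an automorphism $\sigma_x$ of $U$ with $\sigma_x^2=1$ that acts on $D$ by
\[
s_x(y)=y+kB(x,y)x.
\]
Moreover, $\sigma_{-x}=\sigma_x$ and $\varphi\sigma_x\varphi^{-1}=\sigma_{\varphi x}$ for all $\varphi\in\Aut(U)$.
\item If $y\neq x$ is a root of level $k$ with $Q(y-x)=0$, then $W^{y-x}_1\neq\{0\}$.
\item If $k=4$, then $W^{-2x}_1\neq\{0\}$.
\item If $k=2$, then $U$ contains an Ising vector whose weights on $W^y$ lie in $\frac12\Z$ if $B(x,y)=0$, and in $\frac1{16}+\Z$ otherwise.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\alpha$ span a line with $\langle\alpha,\alpha\rangle=2/k$, and let $\pi_\lambda$ be the Heisenberg module with lowest-weight vector $\ee_\lambda$, $\lambda\in\Q\alpha$. Fix a positive integer $m_0$ that annihilates $D$ and all values of $Q$. Then $L=m_0\Z\alpha$ is an even lattice, and $(x,\alpha+L)$ generates an isotropic subgroup for $U\otimes V_L$. So
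\[
\tilde U=\bigoplus_{j\in\Z}W^{jx}\otimes\pi_{j\alpha}
\]
is a strongly rational \voa{}. It has a module $\tilde W(y,\lambda)=\bigoplus_jW^{y+jx}\otimes\pi_{\lambda+j\alpha}$ whenever $B(x,y)+\langle\alpha,\lambda\rangle=0\pmod 1$.

Since $U_1=\{0\}$, the line $\C\alpha$ is its own centraliser in the reductive Lie algebra $\tilde U_1$. The summand $j=1$ contains a vector of weight one. Hence $\tilde U_1\cong\mathfrak{sl}_2$, with roots $\pm\alpha$ and coroot $\alpha^\vee=k\alpha$. Its level is $\langle\alpha^\vee,\alpha^\vee\rangle/2=k$, which is therefore an integer. The weight spaces of $\tilde W(y,\lambda)$ are finite-dimensional $\mathfrak{sl}_2$-modules, so that $m=\langle\alpha^\vee,\lambda\rangle$ is an integer. Thus $kB(x,y)=0$ in $\Q/\Z$ for all $y$, which proves (1). Note that $m=-kB(x,y)\pmod k$ and $\lambda=m\alpha/2$.

Complete $\alpha^\vee$ to a standard triple by $X^\pm$. The inner automorphism
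\[
w=\exp(X^+_0)\exp(-X^-_0)\exp(X^+_0)
\]
maps $\alpha$ to $-\alpha$. So it preserves the commutant $U$ of $\alpha$, and we set $\sigma_x=w|_U$. The torus $\exp(\C\alpha_0)$ acts trivially on $U$. It contains $w^2$, and another choice of $X^\pm$ changes $w$ only by one of its elements. Hence $\sigma_x^2=1$ and $\sigma_x$ depends only on the extension $\tilde U$. The two naturality statements then follow from the uniqueness of simple-current extensions. On $\tilde W(y,\lambda)$ the operator $w$ maps $W^y\otimes\ee_\lambda$ onto $W^{y-mx}\otimes\ee_{-\lambda}$. This proves (2).

In (3) we have $B(x,y)=-2/k$, so we may take $\lambda=\alpha$. If $\psi\in W^y$ is a non-zero vector of lowest weight, then $\psi\otimes\ee_\alpha$ has conformal weight $1$ and $\alpha^\vee$-weight $2$. Its image under $X^-_0$ is a non-zero vector of weight one in $W^{y-x}\otimes\pi_0$. As $\rho(W^{y-x})>0$, it lies in $W^{y-x}_1\otimes\ee_0$.

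If $k=4$, then $2x\neq0$, since otherwise $\mathbf 1\otimes\ee_{2\alpha}$ would lie in $\tilde U_1$. Now (4) is (3) for $y=-x$.

If $k=2$, the commutant of $\alpha$ in $L_{\widehat{\mathfrak{sl}}_2}(2,0)\subseteq\tilde U$ is generated by an Ising vector, which lies in $U$. On the integrable modules of level $2$ its weights lie in $\frac12\Z$ if the $\alpha^\vee$-weights are even, and in $\frac1{16}+\Z$ if they are odd. This gives (5).
\end{proof}


\section{Twisted Modules}\label{sec:twisted}
In this section we assume $V_1=\{0\}$. We show that either $V\cong V^\natural$ or every non-trivial automorphism of $V$ gives rise to a root.

We begin with positivity. The comparison of characters is as in \cite{Moe18}.
\begin{lem}\label{lem:pos}
If $g\neq1$, then $\rho(V(g))>0$.
\end{lem}
\begin{proof}
For $t>0$, equation~\eqref{eq:S} gives $\ch_{V(g)}(it)=|T_g(i/t)|\leq J(i/t)=J(it)$. As $t\to\infty$ the right-hand side is $q^{-1}+O(q)$. So $V(g)$ has no negative weights, and if it has a vector $v\neq0$ of weight $0$, then it has none of weight $1$. In that case $L_{-1}v=0$, so that $v$ generates a copy of $V^g$ (\cite{Li94}, Proposition~3.4). But $V^g$ does not occur in $V(g)$.
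\end{proof}

\begin{prop}[\cite{Car18}, Theorem~4.5]\label{prop:carnahan}
Let $\zeta\in\Aut(V_\Lambda)$ have finite order and type~$0$. If $\zeta$ fixes no non-zero vector of weight one and $\rho(V_\Lambda(\zeta))>1$, then $V_\Lambda^{\orb(\zeta)}\cong V^\natural$.
\end{prop}

The following consequence is essentially Tuite's argument \cite{Tui95}.
\begin{prop}\label{prop:leech}
If $V(g)_1\neq\{0\}$ for some $g\in\Aut(V)$, then $V\cong V^\natural$.
\end{prop}
\begin{proof}
Such a $g$ has type~$0$ and order $n>1$, and $V'=V^{\orb(g)}$ has $V'_1\neq\{0\}$. The inverse-orbifold automorphism $\zeta$ fixes no non-zero vector in $V'_1$. A finite-order automorphism of a non-zero semisimple Lie algebra always has such a fixed vector (\cite{Kac90}, Chapter~8). Hence $V'\cong V_\Lambda$.

A vector of weight one in $V'(\zeta)=\bigoplus_iW^{(i,1)}$ would lie in $W^{(0,1)}\subseteq V$, so there is none. Suppose that some $x=(i,1)$ is a root. Its level is a multiple of $n$ by Proposition~\ref{prop:root}(1), and $Q(x)\in(1/n)\Z$. So the level is $n$ and $x=(-1,1)$. Then $s_x(a,b)=(b,a)$, and $V$ and $V'$ have the same character, which is false. Thus $\rho(V'(\zeta))>1$ and Proposition~\ref{prop:carnahan} applies.
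\end{proof}

We call $V$ \emph{fake} if $V_1=\{0\}$ and $V\not\cong V^\natural$. By Proposition~\ref{prop:leech}, no twisted module of a fake $V$ has a non-zero vector of weight one. For $g$ of order $n$ we set $k(g)=n\,h(g)$.

\begin{thm}\label{thm:ground}
Let $V$ be fake and $g\neq1$. Then the vectors of weight less than $1$ in $V(g)$ span a one-dimensional space, of weight $1-1/k(g)$.
\end{thm}
\begin{proof}
Let $A=\langle g\rangle$ have order $n$, put $N=k(g)$ and choose $x\in D$ in the sector $g$. Then $NQ(x)=0$. Also $Nx=0$, because $Nx\in\hat A$, $B(x,Nx)=2NQ(x)=0$ and $B(x,\cdot)$ is injective on $\hat A$. For $c,d\in\Z$ and $\chi\in\hat A$ define
\[
\theta(c,\chi)=cQ(x)+B(x,\chi)\in\tfrac1N\Z/\Z,\qquad
Z_{c,d}=\sum_{\chi\in\hat A}\e(d\,\theta(c,\chi))\ch_{cx+\chi}.
\]
These depend only on $c$ and $d$ modulo $N$. Since $Q(cx+\chi)=c\,\theta(c,\chi)$, the first formula in \eqref{eq:weil} gives $Z_{c,d}(\tau+1)=Z_{c,c+d}(\tau)$. In the second formula the sum over $\chi$ restricts $\beta$ to $dx+\hat A$, which gives $Z_{c,d}(-1/\tau)=Z_{d,-c}(\tau)$. Hence
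\begin{equation}\label{eq:cov}
Z_{c,d}(M\tau)=Z_{(c,d)M}(\tau)\quad\text{for all }M\in\SL_2(\Z).
\end{equation}
In particular, the average
\[
\bar Z=\frac1{N^2}\sum_{c,d\bmod N}Z_{c,d}=\frac1N\sum_{c\bmod N}\;\sum_{\theta(c,\chi)=0}\ch_{cx+\chi}
\]
is invariant under $\SL_2(\Z)$. The modules in the last sum have integral weights and no vectors of weight one. If $cx+\chi=0$, then $n\mid c$ and $\theta(c,\chi)=-cQ(x)$, which vanishes only for $N\mid c$. So the vacuum module occurs once, and $\bar Z=q^{-1}/N+O(q)$.

Now consider
\[
F(\tau)=\sum_{c\in\Z}\;\sum_{\substack{d\in\Z\\(c,d)\neq(0,0)}}\frac{Z_{c,d}(\tau)-\bar Z(\tau)}{(c\tau+d)^2}.
\]
The numerators are periodic with mean zero. Therefore, with the Weierstrass function of the lattice $\Z\tau+\Z$,
\[
F(\tau)=\frac1{N^2}\sum_{(c,d)\in\Z_N^2\setminus\{0\}}\bigl(Z_{c,d}(\tau)-\bar Z(\tau)\bigr)\,\wp\Bigl(\frac{c\tau+d}N\Bigr).
\]
By \eqref{eq:cov}, $F$ is a weakly holomorphic modular form of weight $2$ for $\SL_2(\Z)$. So its constant term is zero.

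We compute this constant term from the first expression. The terms with $c=0$ contribute nothing, as $V_1=\{0\}$. The terms with $c$ and $-c$ are equal. For $c>0$ we use the Lipschitz formula
\[
\sum_{d\in\Z}\frac{\e(d\theta)}{(c\tau+d)^2}=(2\pi i)^2\sum_{\substack{r>0\\r\in-\theta+\Z}}r\,q^{rc}
\]
and obtain
\begin{equation}\label{eq:count}
\sum_{c\geq1}\;\sum_{\chi\in\hat A}\;\sum_{\substack{r>0\\r\in-\theta(c,\chi)+\Z}}r\,\dim W^{cx+\chi}_{1-rc}=\frac1N.
\end{equation}
Every $r$ on the left is a positive multiple of $1/N$. So exactly one term is non-zero, and it has $r=1/N$ and dimension $1$.

For this term let $\gamma=cx+\chi$. Then
\[
B(x,\gamma)=\theta(c,\chi)+cQ(x)=-1/N+cQ(x).
\]
If $\gamma=0$, then $c=N$ and $0=-1/N\pmod1$, which is absurd. So $\gamma$ is a root of level $N/c$. Proposition~\ref{prop:root}(1) yields $0=(N/c)B(x,\gamma)=-1/c\pmod1$, that is, $c=1$. Finally, every weight $w<1$ of $V(g)$ contributes a term with $c=1$ and $r=1-w$ to \eqref{eq:count}. The claim follows.
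\end{proof}

\begin{cor}\label{cor:roots}
Let $V$ be fake and $A\leq\Aut(V)$ abelian. Then $V^A$ has group-like fusion. Each sector $g\neq1$ contains exactly one root $x_g$, of level $k(g)$, and there are no other roots. No root has level $4$, and
\begin{equation}\label{eq:sep}
Q(x-y)\neq0\quad\text{for distinct roots $x,y$ of the same level.}
\end{equation}
\end{cor}
\begin{proof}
The projective action of $A$ on $V(g)$ preserves a line, so its cocycle is trivial. Now apply Section~\ref{sec:abelianorb}, Theorem~\ref{thm:ground} and Proposition~\ref{prop:root}(3),(4).
\end{proof}


\section{Abelian Groups of Automorphisms}\label{sec:abelian}
In this section and the next, $V$ is fake and $G=\Aut(V)$. We use the roots to restrict the abelian subgroups of $G$.

\begin{lem}\label{lem:cyclic}
Let $g\in G$ have order $n>1$ and let $h=h(g)$.
\begin{enumerate}
\item We have $h\mid24$, and $h(g^d)=h/(h,d)$ for $d\mid n$.
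\item If $n$ is $2$ or a prime $p\geq5$, then $k(g)=n$. If $n=4$, then $k(g)=8$.
\item The order $n$ is neither $16$ nor the square of an odd prime.
\end{enumerate}
\end{lem}
\begin{proof}
Take $A=\langle g\rangle$ and $x=x_g$, so that $nQ(x)=-1/h$. The sector $g^d$ contains $dx$, and $(n/d)Q(dx)=-d/h$. This gives the formula for $h(g^d)$. The function $nQ$ is constant on sectors. For $j$ coprime to $n$ we compare $jx$ with $x_{g^j}$ and find $h(g^j)=h$ and $j^2=1\pmod h$. Hence $h\mid24$.

Item (2) follows from (1) and $h\mid n$, because no root has level $4$.

For (3) let $d$ be a proper divisor of $n$ and let $y=x_{g^d}$ have level $l$. Since $y-dx\in\hat A$ is isotropic,
\[
dB(x,y)=-\frac1l-\frac{d^2}{nh},\qquad\text{while}\qquad lB(x,y)=0.
\]
If $n=p^2$ is odd, take $d=p$. Then $h\in\{1,3\}$ and $l=p$, so $1/p+1/h\in\Z$, which is impossible. If $n=16$, take $d=4$. Then $l=8$ and $h=8$ by (1) and (2). So $4B(x,y)=-1/4$, contradicting $8B(x,y)=0$.
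\end{proof}

\begin{prop}\label{prop:rank}
The group $G$ has no subgroup $A$ isomorphic to $\Z_2^3$, $\Z_4\times\Z_2$ or $\Z_3^3$.
\end{prop}
\begin{proof}
Let $A\cong\Z_2^3$. All roots have level $2$, so distinct roots satisfy $B(x,y)=1/2$ by \eqref{eq:sep}. Let $x,y,z$ be roots in independent sectors. Then $s_y(z)=y+z$ is a root different from $x$ and orthogonal to $x$, a contradiction.

Let $A=\langle a\rangle\times\langle t\rangle\cong\Z_4\times\Z_2$. The roots $x=x_a$ and $y=x_{at}$ have level $8$, and $x\neq\pm y$. Both $x+y$ and $x-y$ lie in sectors of involutions, so $Q(x\pm y)\in\{0,1/2\}$. The sum of these two values is $2Q(x)+2Q(y)=1/2$. So one of them vanishes, contradicting \eqref{eq:sep}.

Let $A\cong\Z_3^3$. The roots have level $3$ or $9$. The function $3Q$ descends to a quadratic form on $A$ that takes only the values $0$ and $-1/3$. It therefore has rank at most one and vanishes on a plane. The eight roots over this plane have level $3$. By \eqref{eq:sep}, roots $x\neq\pm y$ of level $3$ are orthogonal. So these eight roots span a non-degenerate subgroup $Y$ of order $3^4$, and $|Y^\perp|=9$.

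We claim that the other $18$ roots lie in $Y^\perp$, which is absurd. For roots of level $3$ we have just seen this. Let $z$ have level $9$, let $y$ have level $3$ and write $B(z,y)=u/3$. The root $s_z(y)=y+3uz$ lies in the same sector as $y$, so $3uz=0$. Pairing with $z$ gives $3\mid u$, as claimed.
\end{proof}

\begin{prop}\label{prop:ogg}
Every prime divisor of $|G|$ is one of $2$, $3$, $5$, $7$, $11$, $13$, $17$, $19$, $23$, $29$, $31$, $41$, $47$, $59$, $71$.
\end{prop}
\begin{proof}
Let $g$ have prime order $p\geq5$, hence type~$0$. Form the functions $Z_{c,d}$ from the proof of Theorem~\ref{thm:ground} with $x=(1,0)$. The root in the sector $g^c$ is $(c,-c^{-1})$. So, up to positive powers of $q$, $Z_{c,d}$ equals $q^{-1}$ if $p\mid c$, and $\e(-dc^{-1}/p)q^{-1/p}$ otherwise. These expressions do not change if $(c,d)$ is multiplied by a unit $j$ modulo $p$. By \eqref{eq:cov}, the modular function $Z_{0,j}-Z_{0,1}$ vanishes at all cusps and so is zero. Thus $T=Z_{0,1}$ is invariant under $\Gamma_0(p)$.

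Next, $T(-1/(p\tau))=Z_{1,0}(p\tau)=q^{-1}+O(q)$. Hence $T(\tau)-T(-1/(p\tau))$ vanishes at both cusps of $X_0(p)$ and is zero. So $T$ is a function on $X_0^+(p)$ with a single, simple pole, and this curve has genus zero. By \cite{Ogg75} this happens only for the listed primes.
\end{proof}


\section{Involutions and Normalisers}\label{sec:normal}
In this section we show that the involutions of $G$ come from Ising vectors, and we construct new elements of $G$ as products of reflections.

\begin{prop}\label{prop:six}
The product of two involutions of $G$ has order at most $6$.
\end{prop}
\begin{proof}
Let $t$ be an involution and $A=\langle t\rangle$. The root $x_t$ has level $2$ and pairs non-trivially with the non-zero element of $\hat A$. By Proposition~\ref{prop:root}(5), $t$ is the Miyamoto involution $\tau_a$ of an Ising vector $a\in V$.

Since $V_0=\C\mathbf1$ and $V_1=\{0\}$, the idempotent $a/2$ is a primitive axis of Monster type $(\frac14,\frac1{32})$ in the algebra $V_2$ \cite{Miy96}. Over a field of characteristic zero, two such axes $a/2$ and $b/2$ generate a Norton--Sakuma algebra (\cite{FMS21}, Theorem~1.6, extending \cite{Sak07,HRS15}). In each of these algebras the orbits of $a$ and $b$ under $\langle\tau_a,\tau_b\rangle$ have at most six elements together. Every reflection in this dihedral group is the Miyamoto involution of one of these elements. So there are at most six reflections.
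\end{proof}

\begin{prop}\label{prop:squares}
Let $g\in G$ have prime order $p\geq5$ and let $j\in\F_p^\times$. Then there is an $f\in G$ with
\[
fgf^{-1}=g^{j^2}\qquad\text{and}\qquad[f,C_G(g)]\leq\langle g\rangle.
\]
Every such $f$ commutes with all elements of $C_G(g)$ of order prime to $p$. If $j^2=-1$, then $f$ can be chosen to be an involution.
\end{prop}
\begin{proof}
Let $A=\langle g\rangle$ and write $x_j=(j,-j^{-1})$ for the root in the sector $g^j$. Then $s_{x_j}(a,b)=(j^2b,j^{-2}a)$. So $\varphi=\sigma_{x_j}\sigma_{x_1}$ acts on $D$ by $(a,b)\mapsto(j^2a,j^{-2}b)$. It stabilises $\hat A$ and lifts to an $f\in G$ with $fgf^{-1}=g^{j^2}$.

An element $y\in C_G(g)$ preserves every sector and hence fixes every root. By Proposition~\ref{prop:root}(2) it commutes with $\varphi$ on $V^g$. So $fyf^{-1}=yg^i$ for some $i$. If the order of $y$ is prime to $p$, then $g^i=1$.

If $j^2=-1$, then $B(x_1,x_j)=0$, so that $\sigma_{x_1}$ and $\sigma_{x_j}$ commute. Then $f^2\in\langle g\rangle$, and we replace $f$ by $f^p$.
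\end{proof}

\begin{prop}\label{prop:three}
Let $c\in G$ have order $3$.
\begin{enumerate}
\item If $h(c)=3$, then $c$ is inverted by an involution.
\item If $h(c)=1$ and $c$ commutes with an involution, then $c$ is conjugate to $c^{-1}$.
\item If $h(c)=1$, then $c$ commutes with no element of order $7$.
\end{enumerate}
\end{prop}
\begin{proof}
In (1) take $A=\langle c\rangle$. Since $B(x_c,x_c)=-2/9$, the root $x_c$ generates $D$, and its reflection is $-1$. The cube of a lift of $\sigma_{x_c}$ is the required involution.

For (2) and (3) let $c$ lie in a cyclic group $A=\langle g\rangle$ of order $3r$, with $r=2$ or $r=7$. By Lemma~\ref{lem:cyclic}, $g$ has type~$0$. So $D=D_3\oplus D_r$ is an orthogonal sum of hyperbolic planes over $\F_3$ and $\F_r$. For $p\in\{3,r\}$ the $p-1$ roots of level $p$ lie in $D_p$, so they are exactly the vectors in $D_p$ with $Q=-1/p$. Write $x=x_g=x'+x''$ with $x'\in D_3$ and $x''\in D_r$. Then $s_x$ acts on the two planes as the reflections in $x'$ and $x''$.

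If $r=2$, then $Q(x')=1/3$ and $Q(x'')=1/2$. Let $v=x''$ and let $u$ be a root of level $3$. Having different non-zero norms in $D_3$, the vectors $u$ and $x'$ are orthogonal. So $\sigma_u\sigma_v\sigma_x$ acts as $-1$ on $D_3$ and as $1$ on $D_2$. It lifts to an element of $G$ inverting $c$.

If $r=7$, then $Q(x')=-1/3$ and $Q(x'')=2/7$. Let $u=x'$. The orthogonal complement of $x''$ in $D_7$ contains a vector of norm $-2/7$, and twice this vector is a root $v$ of level $7$. We have $s_x(u)=-u$, $s_x(v)=v$ and $s_u(v)=v$. So $\sigma_u$, $\sigma_v$ and $\sigma_x$ commute pairwise. Their product is an involution acting as $1$ on $D_3$ and as $-1$ on $D_7$. Since $|A|$ is odd, it lifts to an involution of $V$. This involution inverts an element of order $7$, contradicting Proposition~\ref{prop:six}.
\end{proof}


\section{Order of the Automorphism Group}\label{sec:proof}
In this section we prove the main theorems. Up to and including the proof of Theorem~\ref{thm:bound}, $V$ is fake, $G=\Aut(V)$ and $I$ is the normal subgroup of $G$ generated by the involutions. Standard facts on finite groups can be found in \cite{Gor80}. We count the four-group as dihedral.

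\begin{lem}\label{lem:sylow}
\leavevmode
\begin{enumerate}
\item The Sylow $2$-subgroups of $G$ are cyclic, dihedral, quaternion or semidihedral, of order at most $16$.
\item The Sylow $3$-subgroups have order at most $27$, and $G$ has no abelian subgroup of order $27$.
\item There is no element of order $10$, and $25\nmid|G|$.
\end{enumerate}
\end{lem}
\begin{proof}
By Proposition~\ref{prop:rank}, every abelian $2$-subgroup is cyclic or a four-group. A $2$-group without four-subgroups is cyclic or quaternion, and one with a self-centralising four-subgroup is dihedral or semidihedral. All of these have a cyclic subgroup of index at most $2$. So (1) follows from Lemma~\ref{lem:cyclic}(3).

The $3$-subgroups have exponent $3$ and do not contain $\Z_3^3$. Every group of order $81$ has an abelian subgroup of order $27$. This gives (2).

Let $g$ have order $5$ and let $f$ be an involution inverting $g$ as in Proposition~\ref{prop:squares}. If an involution $t$ commutes with $g$, then it commutes with $f$. The involutions $f$ and $ftg$ then have a product of order $10$, contradicting Proposition~\ref{prop:six}. If $25$ divides $|G|$, then $g$ lies in a subgroup $A\cong\Z_5^2$. The involution $f$ normalises $A$ and acts trivially on $A/\langle g\rangle$. So it centralises an element of order $5$, which we have just excluded.
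\end{proof}

\begin{lem}\label{lem:large}
\leavevmode
\begin{enumerate}
\item For $p\geq7$, the group $I$ centralises every chief factor of $G$ that is a $p$-group.
\item If a prime $p\geq11$ divides $|G|$, then $p\neq13$, $5$ divides $|G|$, and no chief factor is a $p$-group.
\end{enumerate}
\end{lem}
\begin{proof}
If an involution $t$ acts non-trivially on such a chief factor $X/Y$, it inverts a coset $xY\neq Y$. Then $t\cdot xtx^{-1}$ has order divisible by $p$, contradicting Proposition~\ref{prop:six}. This proves (1).

By Propositions \ref{prop:six} and \ref{prop:squares}, no prime $p\geq13$ with $p=1\pmod4$ divides $|G|$. Moreover, if $p\geq5$ divides $|G|$, then $G$ has an element of order $(p-1)/2$. This excludes $19$ and $59$, as there are no elements of order $9$ or $29$. By Proposition~\ref{prop:ogg} the remaining primes $p\geq11$ are $11$, $23$, $31$, $47$ and $71$. For each of them $(p-1)/2$ has a prime factor $r\in\{5,11,23\}$. By induction, $5$ divides $|G|$.

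An element $g$ of order $p$ is normalised but not centralised by an element $f$ of order $r$. Elements of order $5$ are products of two involutions and so lie in $I$. By induction $f\in I$, and then $g\in\langle[f,g]\rangle\leq I$. As there are no elements of order $p^2$, a chief factor that is a $p$-group would contain a non-trivial image of such a $g$. Then $f$ would act non-trivially on it, contradicting (1).
\end{proof}

\begin{lem}\label{lem:seven}
If a chief factor of $G$ is a $7$-group, then $|G|$ divides $3024=2^4\cdot3^3\cdot7$.
\end{lem}
\begin{proof}
Let $X/Y$ be this chief factor and let $g\in X\setminus Y$ have order $7$. Proposition~\ref{prop:squares} provides an element $c$ of order $3$ that acts non-trivially on $\langle g\rangle$ and trivially on $C_G(g)/\langle g\rangle$. By Lemma~\ref{lem:large}(1), $c\notin I$. Hence $h(c)=1$ by Proposition~\ref{prop:three}(1).

If $49$ divided $|G|$, then $g$ would lie in a subgroup $\Z_7^2$, and $c$ would centralise an element of order $7$ in it. This contradicts Proposition~\ref{prop:three}(3). So $49\nmid|G|$ and $|X/Y|=7$. Then $G$ acts on $X/Y$ through an abelian group, so $c$ is not conjugate to $c^{-1}$. Any involution in $C_G(g)$ would commute with $c$. Hence $C_G(g)$ has odd order by Proposition~\ref{prop:three}(2).

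Suppose that $5$ divides $|G|$. The Frattini argument gives $G=Y\,N_G(\langle g\rangle)$. If $5\nmid|Y|$, then $5$ divides $|N_G(\langle g\rangle)|$ and hence $|C_G(g)|$. If $5\mid|Y|$, then $g$ normalises a Sylow $5$-subgroup of $Y$, which has order $5$, and so centralises it. In both cases $g$ commutes with an element $y$ of order $5$. By Proposition~\ref{prop:squares}, applied to $y$, some involution commutes with $g$. This contradiction shows that $5\nmid|G|$, and Lemmas \ref{lem:sylow} and \ref{lem:large}(2) finish the proof.
\end{proof}

We shall use two classification results. By the theorems of Brauer--Suzuki, Gorenstein--Walter and Alperin--Brauer--Gorenstein \cite{GW65,ABG73}, a non-abelian simple group with dihedral, quaternion or semidihedral Sylow $2$-subgroups is one of
\begin{equation}\label{eq:list}
A_7,\quad M_{11},\quad\PSL_2(s)\ (s\text{ odd}),\quad\PSL_3(s)\ (s=3\bmod4),\quad\PSU_3(s)\ (s=1\bmod4).
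\end{equation}
The non-abelian simple groups whose order has no prime factors other than $2$, $3$ and $7$ are $\PSL_2(7)$, $\PSL_2(8)$ and $\PSU_3(3)$ \cite{Her68}. None of these three has order divisible by $49$.

\begin{thm}\label{thm:bound}
Let $V$ be a \strathol{} \voa{} of central charge $24$ with $V_1=\{0\}$ and $V\not\cong V^\natural$. Then $\Aut(V)\cong M_{11}$, or $|\Aut(V)|$ divides one of $2160$, $3024$, $3960$ and $7560$.
\end{thm}
\begin{proof}
The group $G=\Aut(V)$ is finite by Proposition~\ref{prop:finite}. By Lemma~\ref{lem:sylow} its $\{2,3,5\}$-part divides $2160=2^4\cdot3^3\cdot5$. By Lemmas \ref{lem:large} and \ref{lem:seven} we may assume that every abelian chief factor is a $2$-, $3$- or $5$-group. If $G$ is solvable, we are done. So suppose that it is not.

The abelian chief factors have order $2$, $4$, $3$, $9$ or $5$ and hence solvable automorphism groups. The last term of the derived series of $G$ is perfect, so it acts trivially on these factors and therefore centralises the Fitting subgroup. Thus the Fitting subgroup does not contain its centraliser, and $G$ has a component $E$. Put $S=E/Z(E)$ and $C=C_G(E)$.

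A Sylow $2$-subgroup of $E$ is not cyclic, so it contains a four-group or a quaternion group of order $8$. All abelian $2$-subgroups of $G$ are cyclic or four-groups, so a $2$-element centralising such a subgroup belongs to it. Hence $C/Z(E)$ has odd order, and $C$ is solvable by the Feit--Thompson theorem. It follows that $E$ is the only component, so that it is normal, and $G/C$ embeds into $\Aut(S)$. The group $S$ appears in \eqref{eq:list} and has a solvable outer automorphism group. So $S$ is the only non-abelian composition factor, and for $p\geq7$ the $p$-parts of $|G|$ and $|S|$ agree.

Suppose that $Z(E)$ has even order. It contains no four-group, since four-groups are self-centralising in the Sylow $2$-subgroups and $|S|$ is even. So its unique involution is central in $G$. Then $5\nmid|G|$ by Lemma~\ref{lem:sylow}(3), and only the primes $2$, $3$ and $7$ occur by Lemma~\ref{lem:large}(2). Thus $49\nmid|S|$, and $|G|$ divides $3024$.

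Now let $Z(E)$ have odd order. Involutions of $S$ lift to involutions of $E$, so Proposition~\ref{prop:six} holds in $S$. The group $\PSL_2(s)$ contains a dihedral group of order $s+1$, which forces $s\leq11$. The groups $\PSL_3(s)$ and $\PSU_3(s)$ contain $\operatorname{SO}_3(s)\cong\operatorname{PGL}_2(s)$ and hence a dihedral group of order $2(s+1)$, which forces $s\leq5$. But $13$ divides $|\PSL_3(3)|$ and $25$ divides $|\PSU_3(5)|$, so neither occurs. The normal subgroup $C$ is solvable of odd order and centralises an involution. So it is a $3$-group. The remaining cases are these:
\begin{enumerate}
\item If $S$ is $\PSL_2(5)$ or $\PSL_2(9)$, then $|G|$ divides $2160$.
\item If $S=\PSL_2(7)$, then $5\nmid|C|\,|\Aut(S)|$, and $|G|$ divides $3024$.
\item If $S=A_7$, then $G/C\cong A_7$, because the symmetric group $S_7$ contains $\Z_2^3$. So $|G|$ divides $2^3\cdot3^3\cdot5\cdot7=7560$.
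\item If $S=\PSL_2(11)$, then $E=S$, as the Schur multiplier has order $2$. So $G$ contains $C\times S$, and $|C|\leq3$ by Lemma~\ref{lem:sylow}(2). Hence $|G|$ divides $3\,|\Aut(S)|=3960$.
\item If $S=M_{11}$, then again $G$ contains $C\times S$. Since $M_{11}$ contains $\Z_3^2$, we have $C=1$. As $M_{11}$ has no outer automorphisms, $G\cong M_{11}$.\qedhere
\end{enumerate}
\end{proof}

\begin{thm}\label{thm:main}
Let $V$ be a \strathol{} \voa{} of central charge $24$ with more than $7920$ automorphisms. Then $V\cong V_\Lambda^{\orb(g)}$ for a generalised deep hole $g\in\Aut(V_\Lambda)$. Up to isomorphism there are exactly $71$ such \voa{}s, one for each Lie algebra on Schellekens' list.
\end{thm}
\begin{proof}
If $V_1\neq\{0\}$, the first statement is the theorem of \cite{ELMS21} quoted in the introduction. If $V_1=\{0\}$, then $V\cong V^\natural$ by Theorem~\ref{thm:bound}. By construction, $V^\natural=V_\Lambda^{\orb(g)}$ for a lift $g$ of $-1$ \cite{FLM88}. This $g$ is a generalised deep hole in the sense of \cite{MS23}. Indeed, its twisted module has conformal weight $3/2$. For the cycle shape $1^{-24}2^{24}$ the upper bound in the dimension formula is $24+2(-24+12)=0$, which is attained. The weight-one spaces of $V_\Lambda^g$ and $V^\natural$ both have rank $0$.

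Conversely, the $70$ \voa{}s with $V_1\neq\{0\}$ have infinitely many inner automorphisms, and $\Aut(V^\natural)$ is the Monster.
\end{proof}

\begin{rem}\label{rem:open}
One expects Theorem~\ref{thm:main} to hold with no hypothesis on $\Aut(V)$. This is equivalent to the uniqueness conjecture for $V^\natural$. Indeed, if a cyclic orbifold $V$ of $V_\Lambda$ has $V_1=\{0\}$, then the inverse orbifold construction exhibits a twisted $V$-module with a vector of weight one, and $V\cong V^\natural$ by Proposition~\ref{prop:leech}. We have not proved the conjecture. Our arguments build new automorphisms from given ones, so they give no information if $\Aut(V)$ is trivial, and they do not exclude the group $M_{11}$.
\end{rem}


\end{document}
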